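\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mydef}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bom}{\bar\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\Id}{\mathrm{Id}}
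\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{On Quasi-Periodic Sound Waves for the Compressible Free-Boundary Euler Equations with Surface Tension in the Case of a Liquid Drop}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth solutions of the three-dimensional compressible free-boundary Euler equations with surface tension that exist for all time and are quasi-periodic, with any prescribed number of frequencies. They describe radial sound waves in a liquid drop. The flow is isentropic and genuinely nonlinear, the sound can neither escape nor be damped, and yet no shock forms. For almost every value of the sound speed, every finite superposition of radial normal modes is a limit of such solutions after rescaling. The proof turns the free-boundary problem into one scalar equation for the velocity potential at the center of the drop. In characteristic coordinates its linearization is a delay operator, which we invert by a two-sided KAM reduction. Surface tension provides the non-resonance that this requires.
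\end{abstract}

\tableofcontents

\section{Introduction}

A compressible liquid that fills a bounded region $\DD_t\subset\RR^3$ at time $t$, with velocity $u$, density $\rho$ and pressure $p$, obeys the Euler equations
\begin{equation}\label{EE}
\begin{cases}
\rho(\p_tu+u\cdot\nabla u)=-\nabla p, &\text{in }\DD_t,\\
\p_t\rho+\operatorname{div}(\rho u)=0, &\text{in }\DD_t.
\end{cases}
\end{equation}
Its surface is carried by the flow and is subject to surface tension:
\begin{equation}\label{BC}
\p_t+u\cdot\nabla\ \text{ is tangent to }\ \bigcup_t\{t\}\times\p\DD_t,\qquad p=\sigma\mathcal H\ \text{ on }\p\DD_t .
\end{equation}
Here $\sigma>0$ is a constant and $\mathcal H$ is the sum of the principal curvatures. We take the equation of state used by Disconzi and Luo \cite{DL}, with reference density one:
\begin{equation}\label{eos}
p(\rho)=\frac{\kappa}{\gamma}(\rho^\gamma-1),\qquad \kappa>0,\quad\gamma\ge1 .
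\end{equation}
As in \cite{DL}, we refer to $\kappa$ as the sound speed.

It is proved in \cite{DL} that well-prepared solutions of \eqref{EE}--\eqref{eos} converge to incompressible ones as $\kappa\to\infty$, on a short time interval. At finite $\kappa$ the liquid also carries sound, and over long times this is an obstacle to regularity with no incompressible counterpart. Sound cannot leave a drop, nothing damps it, and its speed depends on its amplitude. The classical expectation is that it steepens into shocks.

Our goal is to show that this need not happen. We prove a KAM theorem for \eqref{EE}--\eqref{eos}: a drop can ring forever, with any finite set of its radial tones excited.

\subsection{Radial potential flow and the reference domain}

A ball of radius $\bar R$ at rest is a solution if its density $\bar\rho$ satisfies $p(\bar\rho)=2\sigma/\bar R$. We use $\bar R$, $\bar\rho$ and $\sqrt{p'(\bar\rho)}$ as units of length, density and speed. Apart from $\gamma$, the only parameter left is
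\begin{equation}\label{lambda}
\la=\frac{2\sigma}{\bar R\,\bar\rho\,p'(\bar\rho)}=\frac{2\sigma}{\kappa\bar R+2\gamma\sigma}\in(0,1/\gamma).
\end{equation}
In these units $p(\rho)=\la+(\rho^\gamma-1)/\gamma$ and $2\sigma=\la$. Set
\[
c=\sqrt{p'(\rho)},\qquad h(\rho)=\int_1^\rho\frac{p'(s)}{s}\,ds,\qquad H(r)=h\big(p^{-1}(\la/r)\big),
\]
so that $H(1)=0$ and $H'(1)=-\la$. Given a smooth function $\phi(t,r)$, even in $r$, put
\[
v=\phi_r,\qquad \rho=h^{-1}\big(-\phi_t-\tfrac12v^2\big).
\]
The velocity $u=\nabla\phi(t,|x|)$, the density $\rho(t,|x|)$ and the domain $\DD_t=\{|x|<R(t)\}$ form a smooth solution of \eqref{EE}--\eqref{BC} provided that
\begin{align}
\mathcal Q(\phi):=\p_t\rho+r^{-2}\p_r(r^2\rho v)&=0,\label{cont}\\
\phi_t+\tfrac12v^2+H(r)&=0\quad\text{on }r=R,\label{dyn}\\
v-\p_tR&=0\quad\text{on }r=R.\label{kin}
\end{align}

We look for solutions that depend on time through $\theta=\theta_0+\om t\in\TT^n=(\RR/2\pi\ZZ)^n$, with unknown $\om\in\RR^n$. From now on
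\[
\p_t=\om\cdot\p_\theta,
\]
$R$ is a function on $\TT^n$, and $\phi$ is a function on the reference domain $\Omega=\TT^n\times[-2,2]$. We solve \eqref{cont} on all of $\Omega$, although only the part $|r|\le R$ is occupied by liquid.

\subsection{Background}

Local well-posedness for a compressible liquid with free boundary is due to Lindblad \cite{Li} when $\sigma=0$ and to Coutand, Hole and Shkoller \cite{CHS} when $\sigma>0$. The incompressible limit was established in \cite{LL,DL,LZ}. Recent work treats low regularity \cite{LuZ} and contact angles \cite{HLW}. These results are all local in time.

Sound waves are known to break in many situations. In one dimension, small nonconstant periodic data for an isentropic gas always lead to a singularity \cite{La}, and the resulting weak solution decays \cite{GL}. In three dimensions shocks form from small data even when the sound can disperse \cite{Si,Ch}. It has long been asked whether some mechanism can sustain nonlinear sound without shocks. For a one-dimensional gas with \emph{nonconstant entropy}, asymptotic models have periodic waves \cite{MRS,Pe}, and computations on these models indicate quasi-periodic ones \cite{SR}. Temple and Young \cite{TY} obtained time-periodic solutions of the full equations in that setting. Formal expansions also suggest that spherical geometry inhibits shocks \cite{Che}.

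KAM theory for wave equations began with semilinear problems \cite{Ku,Wa}. It has been extended to nonlinearities with first derivatives \cite{BBP} and to the forced Kirchhoff equation \cite{Mon}, whose wave speed depends on time only. Linear Klein--Gordon equations with quasi-periodic perturbations of top order were reduced to constant coefficients in \cite{BFPT}. For incompressible water waves, which are dispersive, periodic and quasi-periodic solutions were constructed in \cite{PT,BM,BBHM}, among other works.

To our knowledge, Theorem \ref{main} gives the first quasi-periodic sound waves for the compressible Euler equations with a genuinely nonlinear pressure law. It appears to be new also for one frequency, since the flow is three-dimensional and the entropy is constant.

\subsection{The sound speed and the linear frequencies}

The linearization of \eqref{cont}--\eqref{kin} at rest is $\phi_{tt}=\Delta\phi$, with $\phi_t=\la(R-1)$ and $\la\phi_r-\phi_{tt}=0$ on $r=1$. For $\phi=e^{\ii\xi t}\sin(\xi r)/(\xi r)$ we have $\la\phi_r-\phi_{tt}=d(\xi)e^{\ii\xi t}$ on $r=1$, where
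\begin{equation}\label{d}
d(\xi)=\xi\sin\xi+\la\Big(\cos\xi-\frac{\sin\xi}{\xi}\Big).
\end{equation}
Let $\xi_1(\la)<\xi_2(\la)<\cdots$ be the positive zeros of $d$. The \emph{normal modes} of the drop are
\begin{equation}\label{modes}
\sin(\xi_jt+\text{const})\,\frac{\sin\xi_jr}{\xi_jr},\qquad j\ge1 .
\end{equation}
Without surface tension $\xi_j=\pi j$, and all the modes are in resonance. With surface tension, the frequencies depend on $\la$, and hence on $\kappa$, in a non-degenerate way.

\subsection{The main results}

\begin{thm}\label{main}
Fix $\gamma\geq1$, $n\ge1$, positive integers $j_1<\dots<j_n$, nonzero real numbers $a_1,\dots,a_n$, and a compact interval $I\subset(0,1/\gamma)$. Write $\bom=(\xi_{j_1},\dots,\xi_{j_n})$. There are $\ep_0,\delta,C>0$ such that for every $\ep\in(0,\ep_0)$ there is a closed set $\Lambda_\ep\subset I$, with
\[
|I\setminus\Lambda_\ep|\le C\ep^{\delta},
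\]
for which the following holds. For each $\la\in\Lambda_\ep$ there are a vector $\om\in\RR^n$ with rationally independent components, a function $\phi\in C^\infty(\Omega)$ even in $r$, and a function $R\in C^\infty(\TT^n)$ that solve \eqref{cont}--\eqref{kin}. They satisfy $|\om-\bom|\le C\ep^{1/2}$ and, in $C^2$,
\begin{equation}\label{expansion}
\phi=\ep\sum_{i=1}^na_i\sin\theta_i\,\frac{\sin\bom_ir}{\bom_ir}+O(\ep^{3/2}),\qquad
R=1+\frac{\ep}{\la}\sum_{i=1}^na_i\sin\bom_i\cos\theta_i+O(\ep^{3/2}).
\end{equation}
In particular, for every $\theta_0\in\TT^n$, the substitution $\theta=\theta_0+\om t$ gives a $C^\infty$ solution of \eqref{EE}--\eqref{eos} that is defined for all $t\in\RR$ and is quasi-periodic with $n$ frequencies.
\end{thm}

The next theorem follows from the first, and it concerns one fixed liquid.

\begin{thm}\label{ae}
Fix $\gamma\ge1$, $\sigma>0$ and $\bar R>0$. Almost every $\kappa>0$ has the following property. For every finite linear combination $\phi_{\rm lin}$ of the normal modes \eqref{modes}, there are numbers $\ep_l\to0$ and smooth, global, quasi-periodic solutions of \eqref{EE}--\eqref{eos} whose potentials $\phi_l$ satisfy $\ep_l^{-1}\phi_l\to\phi_{\rm lin}$ in $C^2$ on every bounded time interval.
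\end{thm}

\begin{rmk}
The proof of Theorem \ref{main} applies to any pressure law that is smooth in $(\la,\rho)$ near $\rho=1$ and satisfies $p(1)=\la$ and $p'(1)=1$, for $\la$ in a compact subinterval of $(0,1)$.
\end{rmk}

\begin{rmk}
The sound speed may be arbitrarily large, but $\ep_0$ is not claimed to be uniform as $\kappa\to\infty$. We make no assertion about the stability of these solutions or about general small data.
\end{rmk}

\subsection{Strategy, organization of the paper, and discussion of the difficulties}

\subsubsection{Solving from the center outwards}
We treat $r$ as the evolution variable and prescribe the potential at $r=0$. The idea of evolving in space, within a class of functions symmetric under time reversal, is taken from Temple and Young \cite{TY}. Here the starting point is singular, and the singularity is removed by parity. Because $\sigma>0$, condition \eqref{dyn} then determines the free boundary. What remains is \eqref{kin}, a single equation on $\TT^n$ (section \ref{sec center}).

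\subsubsection{The two-sided reduction}
The unperturbed divisors $d(\om\cdot m)$, $m\in\ZZ^n$, accumulate at zero. The perturbation is of top order, since it changes the time that sound needs to cross the drop. We make this time constant by choosing characteristic coordinates, in the manner of Moser's straightening theorem \cite{Mo} and of \cite{PT}. The linearized operator then has symbol $d(\xi)$ plus a small bounded function (section \ref{sec char}).

We need only an inverse of this operator and not its spectrum. We may therefore multiply it on the left and on the right by unrelated operators. The homological equation becomes a B\'ezout identity, which can be solved whenever the symbol is not small at both $\xi$ and $\xi+\nu\cdot m$. Here $\nu$ is the frequency vector in the new coordinates.

\subsubsection{The excited modes}
That condition fails at the zeros $0,\pm\bom_1,\dots,\pm\bom_n$ of $d$, whose differences are close to integer combinations of the frequencies. We add an identity block, a standard algebraic device, and move all these zeros to $\xi=0$ (section \ref{sec matrix}). This produces a determinant with a zero of order $2n+2$. A general perturbation would split it. Lemma \ref{det} shows that the symmetries of the equation prevent this, up to errors that vanish along the iteration.

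\subsubsection{The iteration}
In section \ref{sec closing}, one Newton scheme with approximate inverses, in the sense of Zehnder \cite{Ze}, improves the solution, the coordinates and the reduction together. There is a single parameter, so resonances are excluded by using higher derivatives in $\la$. This is the method of degenerate KAM theory \cite{Ru,BBM,BBHM}. Standard facts are collected in Appendix \ref{app}.

\subsection{List of notations}
\begin{itemize}
\item $D_t=\p_t+v\p_r$ and $\jp{\xi}=(1+|\xi|^2)^{1/2}$.
\item $\xi_0=0$, $\xi_{-j}=-\xi_j$, and $\JJ=\ZZ\setminus\{\pm j_1,\dots,\pm j_n\}$.
\item $f_m$: the Fourier coefficients of $f$ on $\TT^n$. $\Pi_N$: the projection onto $|m|\le N$.
\item $\|f\|_s$: the $C^s$ norm at fixed $\la$. Also $\|f\|_{s,k}=\max_{k'\le k}\sup_\la\|\p_\la^{k'}f\|_s$.
\item $\mathbb W$: the space with norm $\sum_m\jp m|f_m|$. It contains $C^{n+2}(\TT^n)$.
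\item Constants may depend on $\gamma,n,j_i,a_i,I$, but never on $\ep$ or $N$.
\end{itemize}

\section{Preliminary results}

\subsection{The linear frequencies}

\begin{lem}\label{freq}
Let $0<\la<1$. The function $d$ is even and has a double zero at $0$. Its positive zeros are simple, with $\xi_1>2$ and $\xi_{j+1}-\xi_j\ge\pi$. Each $\xi_j$ extends analytically to $\la\in[0,1]$, and
\begin{equation}\label{asym}
|\p_\la^k(\xi_j-\pi j)|\le C_k/j,\qquad k\ge0 .
\end{equation}
No nontrivial finite linear combination of $\xi_1,\xi_2,\dots$ is constant in $\la$.
\end{lem}

\begin{proof}
Near zero, $d(\xi)=(1-\la/3)\xi^2+O(\xi^4)$. For $\xi>0$ let $Z=\xi^2-\la+\ii\la\xi$ and $\Psi=\xi+\arg Z$, with $\arg Z\in(0,\pi)$. Then
\begin{equation}\label{phase}
\xi d(\xi)=|Z|\sin\Psi,\qquad \p_\xi\Psi=1-\frac{\la(\xi^2+\la)}{|Z|^2}=\frac{\xi^2(\xi^2-3\la+\la^2)}{|Z|^2}.
\end{equation}
Thus $\Psi$ is positive, starts from $\pi$, decreases until $\xi^2=3\la-\la^2<2$, and then increases to infinity with slope at most one. Moreover $\Psi(2)\le2+\arctan(2/3)<\pi$. Hence $\xi_j$ is the unique solution $\xi>2$ of
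\[
\xi+G(\xi,\la)=\pi j,\qquad G(\xi,\la)=\arctan\frac{\la\xi}{\xi^2-\la}.
\]
For $\xi\ge2$ and $0\le\la\le1$, the function $G$ is analytic, $G$ and all its derivatives are $O(1/\xi)$, and $1+\p_\xi G$ is bounded away from zero. This proves everything but the last assertion.

Lagrange's inversion formula gives, as a power series in $\la$,
\[
\xi_j=x+\sum_{l\ge1}\frac{(-1)^l}{l!}\,\p_x^{l-1}\big(G(x,\la)^l\big),\qquad x=\pi j .
\]
The coefficient of $\la^k$ in $G$ is an odd polynomial in $1/x$ with leading term $x^{1-2k}$. For $l\le k$, the coefficient of $\la^k$ in $G^l$ therefore has as leading term a positive multiple of $x^{l-2k}$. The $l$-th summand thus contributes a negative multiple of $x^{1-2k}$. Consequently the coefficient of $\la^k$ in $\xi_j$ is $P_k(1/(\pi j))$, where $P_k$ is an odd polynomial of degree exactly $2k-1$ that does not depend on $j$.

If $\sum_jc_j\xi_j$ is constant, then $\sum_jc_jP_k(1/(\pi j))=0$ for all $k\ge1$. The $P_k$ span the odd polynomials, and these take arbitrary values at finitely many distinct positive points. Hence every $c_j$ vanishes.
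\end{proof}

\begin{lem}\label{trans}
There are $k_0\ge2$ and $c_0>0$ such that
\[
\max_{1\le k<k_0}\big|\p_\la^k(\bom\cdot m+\xi_j-\xi_{j'})\big|\ge c_0|m|
\]
for all $\la\in I$, $m\in\ZZ^n\setminus\{0\}$ and $j,j'\in\JJ$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of quadruples $(\la,m,j,j')$ along which every derivative of positive order, divided by $|m|$, tends to zero. Pass to a subsequence along which $\la$, $m/|m|$ and $1/|m|$ converge, and each of $j,j'$ is either constant or tends to infinity in absolute value. An index of the second kind contributes nothing to the limit, by \eqref{asym}. We obtain a function $\bar m\cdot\bom+t\xi_j-t'\xi_{j'}$, with $|\bar m|=1$ and $j,j'\in\JJ$, whose derivatives of positive order all vanish at one point. It is analytic, hence constant. Since $|j|$ and $|j'|$ are not among $j_1,\dots,j_n$, this contradicts Lemma \ref{freq}.
\end{proof}

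\subsection{The equation at the center}\label{sec center}

Smooth tame maps are recalled in Appendix \ref{app}.

\begin{prop}\label{center}
Let $\la_*\in I$. For $(g,\om,\la)$ near $(0,\bom(\la_*),\la_*)$ in $C^\infty(\TT^n)\times\RR^n\times\RR$, there is a unique small $\phi\in C^\infty(\Omega)$, even in $r$, with $\mathcal Q(\phi)=0$ and $\phi|_{r=0}=g$. There is a unique $R$ near $1$ that satisfies \eqref{dyn}. Both are smooth tame functions of $(g,\om,\la)$, and so is
\[
\FF(g,\om,\la)=\la\big(v|_{r=R}-\p_tR\big).
\]
The map $g\mapsto\FF$ commutes with translations of $\TT^n$ and with $g\mapsto-g(-\,\cdot\,)$. It vanishes at $g=0$, where its derivative is the Fourier multiplier $d(\om\cdot m)$.
\end{prop}

\begin{proof}
Let $\phi$ be small and even in $r$, not necessarily a solution. A variation $\psi$ of $\phi$ changes $\rho$ by $-\rho c^{-2}D_t\psi$. Define
\[
\Box z=-\p_t(c^{-1}D_tz)+\p_r(cz_r-vc^{-1}D_tz),\qquad w=r\sqrt{\rho/c}.
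\]
Write $\Box=\p_a\mathsf g^{ab}\p_b$, where $a,b\in\{t,r\}$ and $\mathsf g^{ab}$ is symmetric. Then
\begin{equation}\label{linQ}
r^2\mathcal Q'(\phi)\psi=\p_a(w^2\mathsf g^{ab}\p_b\psi)=w\Big(\Box z-\frac{\Box w}{w}z\Big),\qquad z=w\psi .
\end{equation}
The operator $\Box$ preserves parity in $r$, and $w$ is odd. Hence $\Box w/w$ is smooth and even. For $f$ even in $r$, the problem $\mathcal Q'(\phi)\psi=f$, $\psi|_{r=0}=\dot g$ is therefore equivalent to the regular problem
\[
\Box z-\frac{\Box w}{w}z=r\sqrt{c/\rho}\,f,\qquad z|_{r=0}=0,\quad z_r|_{r=0}=\sqrt{\rho/c}\;\dot g .
\]

On each strip $(t,r)\mapsto(\theta_0+\om t,r)$ this is a strictly hyperbolic Cauchy problem in two variables, with $r$ as time, because $|v|<c$. It has a unique solution, which depends smoothly on $\theta_0$. By uniqueness these solutions define a function $z$ on $\Omega$, and $z$ is odd in $r$. The three functions $z$ and $(D_t\pm c\p_r)z$ satisfy a system of the form \eqref{transport}. By Lemma \ref{linear}, $z$ and $\psi=z/w$ are smooth tame functions of $(\phi,\om,\la,f,\dot g)$.

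Theorem \ref{NM} now applies to the map $(\phi,\om,\la)\mapsto(\mathcal Q(\phi),\phi|_{r=0},\om,\la)$ and produces $\phi$. Since $H'(1)=-\la\ne0$, equation \eqref{dyn} is solved for $R$ by inverting a diffeomorphism in $r$ near $r=1$. The symmetries follow from uniqueness, and the derivative at $g=0$ from the computation leading to \eqref{d}.
\end{proof}

After dividing $I$ into finitely many intervals, we may assume that the neighborhood in Proposition \ref{center} contains $(0,\bom(\la),\la)$ for all $\la\in I$. Our task is to solve $\FF=0$.

\subsection{Symbols}\label{sec symbols}

A \emph{symbol} is a smooth scalar or matrix function $P(\vt,\xi)=\sum_mP_m(\xi)e^{\ii m\cdot\vt}$ on $\TT^n\times\RR$. Given $\nu\in\RR^n$, set
\[
\Op(P)f=\sum_mP(\vt,\nu\cdot m)f_me^{\ii m\cdot\vt},\qquad
P\#Q=\sum_mP(\vt,\xi+\nu\cdot m)Q_m(\xi)e^{\ii m\cdot\vt}.
\]
The product $\#$ is associative, and $\Op(P\#Q)=\Op(P)\Op(Q)$.

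We call $P$ \emph{bounded} if it is bounded together with all its derivatives. We call it \emph{decaying} if it is $O(\jp\xi^{-1})$ together with all its derivatives. For a decaying symbol we put $\|P\|_s=\sup_\xi\jp\xi\|P(\cdot,\xi)\|_s$. For a bounded one we omit the weight. In $\|P\|_{s,k}$ we allow up to $k$ derivatives in the pair $(\la,\xi)$.

For $\nu$ in a bounded set we have $\jp\xi\le C\jp m\jp{\xi+\nu\cdot m}$. The product of a bounded and a decaying symbol, in either order, is therefore decaying. Summing the Fourier series gives
\begin{equation}\label{product}
\|P\#Q\|_s\le C_s\big(\|P\|_s\|Q\|_{n+2}+\|P\|_0\|Q\|_{s+n+2}\big).
\end{equation}
The same bound holds for $\Op(P)f$, with $f$ in place of $Q$. The norm of $\Op(P)$ on $\mathbb W$ is at most $C\|P\|_{n+2}$.

Our matrices act on $\mathbb C^{2n+1}$, with basis $\ee_0,\ee_{\pm1},\dots,\ee_{\pm n}$. Let $J\ee_i=\ee_{-i}$ for $|i|\le n$, and let $J=1$ in the scalar case. A symbol is \emph{reversible} if every $P_m(\xi)$ is real and $P_{-m}(-\xi)=JP_m(\xi)J$. A function $f$ on $\TT^n$ is \emph{even} if the $f_m$ are real and $f_{-m}=Jf_m$. It is \emph{odd} if the $f_m$ are purely imaginary and $f_{-m}=-Jf_m$. For scalars these are the usual real even and real odd functions. Products of reversible symbols are reversible, and their operators preserve both classes.

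\section{The linearized operator}

\subsection{Characteristic coordinates}\label{sec char}

Consider $\ep,\alpha\in\RR$, $\om\in\RR^n$ and odd functions $g,\eta$ on $\TT^n$, near the \emph{base point}
\[
\ep=0,\qquad g=g^0:=\sum_ia_i\sin\theta_i,\qquad\om=\bom,\qquad\eta=0,\qquad\alpha=1 .
\]
Let $\phi$ and $R$ be given by Proposition \ref{center} for the datum $\ep g$. Define
\[
E_1=\ep^{-1}\FF(\ep g,\om,\la)=\int_0^1\p_g\FF(s\ep g,\om,\la)g\,ds,\qquad
\mathcal L=\p_gE_1=\p_g\FF(\ep g,\om,\la).
\]
The integral shows that $E_1$ is smooth tame also at $\ep=0$.

Next define $\tilde T$ and $X$ on $\Omega$ by the transport equations
\begin{equation}\label{eikonal}
(D_t\mp c\p_r)(T\pm X)=0,\qquad T=\alpha t+\tilde T,\qquad \tilde T|_{r=0}=\eta,\quad X|_{r=0}=0 .
\end{equation}
Only the derivatives $T_t=\alpha+\p_t\tilde T$ and $T_r=\tilde T_r$ of $T$ occur here, and they are functions on $\Omega$. Put
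\[
\nu=\om/\alpha,\qquad\vt=\theta+\nu\tilde T,\qquad\p_T=\nu\cdot\p_\vt,\qquad\vt_R=\vt|_{r=R},\qquad E_2=X|_{r=R}-1 .
\]
At the base point $(\vt,X)=(\theta,r)$ and $E_1=E_2=0$. Near it, $(\vt,X)$ is a coordinate system whose range contains $\TT^n\times[-\frac32,\frac32]$, and $\vt_R$ is a diffeomorphism of $\TT^n$. The chain rule gives
\[
\p_t=T_t\p_T+X_t\p_X,\qquad\p_r=T_r\p_T+X_r\p_X .
\]
By uniqueness, $\phi,v,\tilde T,E_1$ are odd in $\theta$, while $\rho,c,R,X,E_2$ are even. The equation $E_2=0$ says that the free boundary is $\{X=1\}$.

\begin{prop}\label{factor}
Near the base point we have $\mathcal L=\mathcal A\Op(K)\mathcal B+\mathcal R$, with the following properties.
\begin{enumerate}
\item Each of $\mathcal A,\mathcal B$ is composition with an odd diffeomorphism of $\TT^n$, followed by multiplication by an even function. Both are the identity at the base point.
\item The symbol $K$ is reversible and has the form
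\begin{equation}\label{K}
K(\vt,\xi)=d(\xi)+b_+(\vt)e^{\ii\xi}+b_-(\vt)e^{-\ii\xi}+\int_{-1}^1b(\vt,y)e^{\ii\xi y}\,dy,
\end{equation}
where $b_\pm$ and $b$ vanish at the base point.
\item The diffeomorphisms, the multipliers, $b_\pm$ and $b$ are smooth tame functions of $(\ep,g,\om,\eta,\alpha,\la)$.
\item For some fixed $s_1$,
\begin{equation}\label{rem}
\|\mathcal Rf\|_{n+2}\le C\big(\|E_1\|_{n+3}+\|E_2\|_{n+3}\big)\|f\|_{s_1}.
\end{equation}
\end{enumerate}
Moreover,
\begin{equation}\label{kernel}
\mathcal L1=0,\qquad\mathcal L\,\p_{\theta_i}g=\p_{\theta_i}E_1 .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal Q'(\phi)\psi=0$ and $\psi|_{r=0}=f$, and let $z=w\psi$.

\emph{The interior equation.} Equations \eqref{eikonal} say that $D_tT=cX_r$ and $D_tX=cT_r$. Therefore
\[
c^{-1}D_tz=X_rz_T+T_rz_X,\qquad cz_r-vc^{-1}D_tz=X_tz_T+T_tz_X .
\]
It follows that $\Box z=(T_tX_r-T_rX_t)(z_{XX}-z_{TT})$. By \eqref{linQ},
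\begin{equation}\label{flat}
z_{XX}-z_{TT}=qz,\qquad z|_{X=0}=0,\qquad z_X|_{X=0}=\mathcal Bf .
\end{equation}
Here $q=(T_tX_r-T_rX_t)^{-1}\Box w/w$, and $\mathcal Bf$ is the function $X_r^{-1}\sqrt{\rho/c}\,f$ on $r=0$, written in the variable $\vt$.

We use Riemann's representation of the solution of \eqref{flat}. For $y_1,y_2\ge0$ with $y_1+y_2\le\frac32$, let $Y$ solve
\begin{equation}\label{riemann}
Y(\vt,y_1,y_2)=1+\int_0^{y_1}\!\!\int_0^{y_2}q\big(\vt+\nu(y_1'-y_2'),\,y_1'+y_2'\big)\,Y(\vt,y_1',y_2')\,dy_2'\,dy_1' .
\end{equation}
With $F=\mathcal Bf$, we then have for $0\le X\le\frac32$
\[
z(\vt,X)=\frac12\int_{-X}^XY\Big(\vt+\nu y,\frac{X-y}2,\frac{X+y}2\Big)F(\vt+\nu y)\,dy .
\]
The kernel $Y$ equals $1$ at $y=\pm X$, and $\p_T$ acts on $F(\vt+\nu y)$ as $\p_y$. Integrate by parts in $y$. We find that on $X=1$ each of
\begin{equation}\label{traces}
z,\qquad z_T,\qquad z_X,\qquad z_{TT}-\tfrac12\p_T\big[F(\vt+\nu)-F(\vt-\nu)\big]
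\end{equation}
is a combination of $F(\vt+\nu)$, $F(\vt-\nu)$ and an integral of $F(\vt+\nu y)$ over $|y|\le1$. The coefficients and kernels are formed from $Y$ and its derivatives.

\emph{The boundary condition.} Let $\mathsf a(\theta)$ be the value on $r=R$ of $-\la/\p_r(\phi_t+\frac12v^2+H)$. It equals $1$ at the base point. By \eqref{dyn}, the variation of $R$ is $\la^{-1}\mathsf aD_t\psi$. With $D'=\p_t+(\p_tR)\p_r$, this gives
\begin{equation}\label{Lformula}
\mathcal Lf=\big[\la\psi_r+\mathsf av_rD_t\psi-D'(\mathsf aD_t\psi)\big]_{r=R}.
\end{equation}
Insert $\psi=z/w$ and change coordinates. Near $r=1$ the bracket becomes
\[
\mathsf A\big(-z_{TT}+B_1z_T+B_2z_X+B_0z\big)+C_1z_{TX}+C_2z_{XX},\qquad\mathsf A=\mathsf a\,(D_tT)(D'T)/w .
\]
Every term of $C_1$ and $C_2$ contains a factor $D'X$ or $D_tX$. On $r=R$ these factors are
\[
D'X=\p_tE_2,\qquad D_tX=\p_tE_2+\ep\la^{-1}E_1X_r .
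\]
Define
\[
\mathcal AF=\mathsf A|_{r=R}\,(F\circ\vt_R),\qquad
\Op(K)F=\big[-z_{TT}+B_1z_T+B_2z_X+B_0z\big]_{X=1},
\]
where the symbol $K$ is read off from the representation of \eqref{traces}. The remainder $\mathcal R$ consists of the terms with $C_1,C_2$, and of the difference between the values on $X=1+E_2$ and on $X=1$. This proves \eqref{rem}.

The operator $F\mapsto-\frac12\p_T[F(\vt+\nu)-F(\vt-\nu)]$ has symbol $\xi\sin\xi$. At the base point $Y=1$, $B_1=0$ and $B_2=-B_0=\la$, so that $K=d$. This gives \eqref{K}. The functions $q,B_0,B_2$ are even in $\vt$ and $B_1$ is odd. Hence $b_-(-\vt)=b_+(\vt)$ and $b(-\vt,-y)=b(\vt,y)$. Since these functions are real, $K$ is reversible. All the operations used are smooth tame, by Appendix \ref{app}.

Finally, $f=1$ gives $\psi=1$ in \eqref{Lformula}. The second identity in \eqref{kernel} is the derivative of the translation symmetry of $\FF$.
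\end{proof}

\subsection{Separating the excited modes}\label{sec matrix}

Let $\Sigma(\xi)$ be the diagonal matrix with entries
\[
\Sigma_{\pm i}=\tanh(\pm\xi-\bom_i)\quad(1\le i\le n),\qquad
\Sigma_0=\frac{d(\xi)}{\jp\xi\prod_{i=1}^n\Sigma_i\Sigma_{-i}} .
\]
It is a bounded symbol. The entry $\Sigma_0$ has the zeros of $d$ other than $\pm\bom_i$, with the same multiplicities.

Fix $\zeta\in C_c^\infty(-\frac12,\frac12)$ equal to $\pi/2$ near $0$. For $|\pm\xi-\bom_i|<\frac12$, let $O(\xi)$ be the rotation from $\ee_0$ towards $\ee_{\pm i}$ through the angle $\zeta(\pm\xi-\bom_i)$. For all other $\xi$ let $O(\xi)=\Id$. By Lemma \ref{freq}, these intervals are disjoint and each contains just one zero of $d$. Set
\[
L=\Sigma\,O\,\diag(1/d,\Id_{2n}),
\]
where the first entry refers to $\ee_0$.

Near $\pm\bom_i$ we have $L\ee_0=(\Sigma_{\pm i}/d)\ee_{\pm i}$. Near the other zeros of $d$, and for large $|\xi|$, we have $L\ee_0=(\Sigma_0/d)\ee_0$. Thus $L$ is a smooth bounded symbol whose column $L\ee_0$ is decaying. Also $\det L=\jp\xi^{-1}$, so $|L^{-1}|\le C\jp\xi$. We record that
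\begin{equation}\label{values}
O(0)=\Id,\qquad O(\pm\bom_i)\ee_0=\ee_{\pm i},\qquad L(\pm\bom_i)\ee_0=\ee_{\pm i}/d'(\bom_i).
\end{equation}

Let $W(\vt)$ be diagonal, with $W\ee_0=\ee_0$ and $W\ee_{\pm i}=e^{\pm\ii\vt_i}\ee_{\pm i}$. Define
\begin{equation}\label{bigK}
\mathbf K=W^{-1}\#L\#\diag(K,\Id_{2n})\#O^{-1}\#W .
\end{equation}
All five factors are reversible. If $K$ is replaced by $d$, the right side becomes the diagonal matrix with entries $\Sigma_0(\xi)$ and $\tanh(\pm\xi+\nu_i-\bom_i)$. The contribution of $K-d$ is decaying, because $K-d$ is bounded and meets only the column $L\ee_0$. Let $M^0(\xi)$ be the diagonal matrix with
\[
M^0\ee_0=\Sigma_0(\xi)\,\ee_0,\qquad M^0\ee_{\pm i}=\pm\tanh\xi\ \ee_{\pm i}.
\]
We have shown that $\mathbf K-M^0$ is decaying and vanishes at the base point.

\subsection{States and their determinants}

\begin{mydef}
A \emph{state} is a tuple $\xx=(g,\om,\eta,\alpha,U,V,M)$, smooth in $\la\in I$, of the following kind. The functions $g,\eta$ are odd. The matrix symbols $U,V,M$ are reversible, $M$ does not depend on $\vt$, and $U-\Id$, $V-\Id$, $M-M^0$ are decaying. Its \emph{residual} is $E=(E_1,E_2,E_3)$, where
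\[
E_3=U\#\mathbf K\#V-M .
\]
Let $\xx^0=(g^0,\bom,0,1,\Id,\Id,M^0)$. A state is \emph{admissible} if $\|\xx-\xx^0\|_{s_0,k_0}\le\delta_0$. It has \emph{degree $N$} if $\Pi_N\xx=\xx$.
\end{mydef}

Here $k_0$ comes from Lemma \ref{trans}. The symbols in $\xx-\xx^0$ and $E_3$ are always measured with the weight $\jp\xi$. We fix $s_0>s_1+n+3$ large and then $\delta_0$ small, and we assume $|\ep|\le\delta_0$. We require that the finitely many smooth tame maps above, and their derivatives of order at most $k_0+2$, satisfy tame estimates with loss $s_0$ on admissible states. We also require that $\Op(U)$ and $\Op(V)$ be within $\frac12$ of the identity on $\mathbb W$. Below, $\delta_0$ is decreased finitely many more times.

The residual of $\xx^0$ vanishes when $\ep=0$. Hence, at each $\la$ and for admissible $\xx,\xx'$,
\begin{equation}\label{lip}
\|E(\xx^0)\|_0\le C|\ep|,\qquad\|E(\xx)-E(\xx')\|_0\le C\|\xx-\xx'\|_{s_0}.
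\end{equation}
In the second bound, the dependence of $\#$ on $\nu$ costs one derivative in $\xi$ of the factors, and admissibility provides it. For a scalar function $f$ we write
\[
\mathcal Uf=\Op(U\#W^{-1}\#L)\big((\mathcal A^{-1}f)\,\ee_0\big).
\]

\begin{lem}\label{det}
For an admissible state there are real functions $\mu_j(\la)$, $j\in\JJ$, depending only on $M$, such that $\mu_0=0$ and
\begin{equation}\label{mu}
\|\mu_j-\xi_j\|_{C^{k_0}(I)}\le C\delta_0/\jp j .
\end{equation}
With $\mathcal Z=\{\mu_j:j\in\JJ\}$ and a fixed $c_1>0$, we have for all $\xi\in\RR$ and $\la\in I$
\begin{equation}\label{detbound}
|\det M(\xi)|\ge c_1\dist(\xi,\mathcal Z)^{2n+2}-C\|E\|_{n+3}.
\end{equation}
\end{lem}

\begin{proof}
\emph{The region $|\xi|\ge1$.} We have $\det M^0=(-1)^n\Sigma_0\tanh^{2n}\xi$. Its zeros in this region are the $\xi_j$ with $j\in\JJ\setminus\{0\}$. By \eqref{phase}, its modulus is comparable to the distance from these zeros, and that distance is bounded. The function $\det M$ is real. It differs from $\det M^0$ by $O(\delta_0/\jp\xi)$, together with $k_0$ derivatives in $(\la,\xi)$. The implicit function theorem gives simple zeros $\mu_j$ that satisfy \eqref{mu}, and the bound $|\det M|\ge C^{-1}\dist(\xi,\mathcal Z)$. This implies \eqref{detbound} here.

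\emph{The matrix $M(0)$.} Let $\mathbb E=\ker(J-\Id)$, which has dimension $n+1$. We claim that
\begin{equation}\label{M0}
\big\|M(0)|_{\mathbb E}\big\|\le C\|E\|_{n+3}.
\end{equation}
Let $f$ be one of the $n+1$ even functions $1,\p_{\theta_1}g,\dots,\p_{\theta_n}g$, and put
\[
\yy=\Op(V)^{-1}\Op(W^{-1}\#O)\big((\mathcal Bf)\,\ee_0\big)\in\mathbb W .
\]
This function is even, so its mean $\yy_0$ lies in $\mathbb E$. By \eqref{values}, the $n+1$ means are within $C\delta_0$ of $\ee_0$ and $\frac12a_i(\ee_i+\ee_{-i})$. They therefore form a uniformly independent basis of $\mathbb E$. By \eqref{bigK} and Proposition \ref{factor},
\[
\Op(M)\yy=\mathcal U(\mathcal Lf-\mathcal Rf)-\Op(E_3)\yy .
\]
The right side is $O(\|E\|_{n+3})$ in $\mathbb W$, by \eqref{rem} and \eqref{kernel}. The mean of the left side is $M(0)\yy_0$. This proves \eqref{M0}.

\emph{The region $|\xi|\le1$.} Write $M$ in blocks $M_{11},M_{12},M_{21},M_{22}$ with respect to $\mathbb E\oplus\mathbb E^\perp$. Since $M(-\xi)=JM(\xi)J$, the diagonal blocks are even in $\xi$ and the other two are odd. By \eqref{M0}, subtracting $M_{11}(0)$ from the first block changes the determinant by $O(\|E\|_{n+3})$. Hence
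\[
\det M(\xi)=\xi^{2n+2}\det\begin{pmatrix}\xi^{-2}\big(M_{11}(\xi)-M_{11}(0)\big)&\xi^{-1}M_{12}(\xi)\\[2pt]\xi^{-1}M_{21}(\xi)&M_{22}(\xi)\end{pmatrix}+O(\|E\|_{n+3}).
\]
As $k_0\ge2$, the displayed matrix is within $C\delta_0$ of the corresponding matrix for $M^0$. The latter has determinant $\xi^{-2n-2}\det M^0$, which is bounded away from zero for $|\xi|\le1$ by Lemma \ref{freq}. Since $0\in\mathcal Z$, \eqref{detbound} follows.
\end{proof}

\section{Closing the iteration}\label{sec closing}

\subsection{The non-resonance conditions}

Let $\tau=k_0(k_0+1)(n+2)$. For an admissible state, we say that $\la\in I$ is \emph{$N$-non-resonant} if
\begin{equation}\label{nonres}
|\nu\cdot m+\mu_j-\mu_{j'}|\ge4N^{-\tau}\qquad\text{for all }0<|m|\le N\text{ and }j,j'\in\JJ .
\end{equation}

\begin{lem}\label{measure}
For every admissible state and $N\ge1$, the $N$-non-resonant parameters form a closed set whose complement in $I$ has measure at most $C/N$.
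\end{lem}

\begin{proof}
Each condition in \eqref{nonres} is closed. By Lemma \ref{trans}, \eqref{asym} and \eqref{mu}, for small $\delta_0$, Lemma \ref{sublevel} applies with uniform constants to all the functions
\[
|m|^{-1}(\nu\cdot m+\mu_j-\mu_{j'})\qquad\text{and}\qquad|m|^{-1}(\nu\cdot m+\pi l),\quad l\in\ZZ .
\]
For the second family we use Lemma \ref{trans} with $j=j'=0$.

Since $\mu_j=\pi j+O(1/\jp j)$, a condition can fail only if $|j-j'|\le CN$. Let $N'=N^{k_0(n+2)}$. There are at most $CN^{n+1}N'$ such conditions with $\min(|j|,|j'|)\le N'$, and each fails on a set of measure at most $CN^{-\tau/k_0}$. If any other condition fails, then $|\nu\cdot m+\pi l|\le C/N'$ for some $|l|\le CN$. There are at most $CN^{n+1}$ pairs $(m,l)$, and each accounts for measure at most $C(N')^{-1/k_0}$. Both totals are at most $C/N$.
\end{proof}

\subsection{One step of the scheme}

We measure the high norms of a state by
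\[
\Gamma_s(\xx)=1+\|\xx-\xx^0\|_{s,0}+\|\xx-\xx^0\|_{0,k_0+1}.
\]

\begin{prop}\label{step}
There are $\beta\ge s_0+\tau+3$ and $N_*$ such that the following holds, with $A=20k_0\beta$. Let $N\ge N_*$ and $\varrho=N^{-\tau-2}$. Let $\xx$ be a state of degree $N$ with
\[
\|\xx-\xx^0\|_{s_0,k_0}\le\delta_0/2,\qquad\Gamma_{3A}(\xx)\le N^{4\beta}.
\]
Let $\Lambda\subset I$ be a closed set of $N$-non-resonant parameters, and suppose that $\|E(\xx)\|_0\le N^{-A}$ on the $2\varrho$-neighborhood of $\Lambda$ in $I$. Then there is a state $\xx_+$ of degree $N$ such that
\begin{gather}
\Gamma_s(\xx_+)\le C_sN^\beta\,\Gamma_s(\xx)\quad\text{for all }s,\label{growth}\\
\|\xx_+-\xx\|_{0,0}\le N^{\beta-A},\qquad\|\xx_+-\xx\|_{s_0,k_0}\le N^{-1},\label{increment}\\
\|E(\xx_+)\|_0\le N^{\beta-2A}\quad\text{on the $\varrho$-neighborhood of }\Lambda .\label{newres}
\end{gather}
\end{prop}

\begin{proof}
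In this proof, an exponent $C$ in $N^C$ is independent of $\beta$, $s$, $N$ and $\ep$. Finitely many such exponents occur. We take $\beta$ larger than all of them, and then $N_*$ large.

Let $\Lambda'$ be the $2\varrho$-neighborhood of $\Lambda$. Choose a smooth cutoff $0\le\chi(\la)\le1$, supported in $\Lambda'$ and equal to one on the $\varrho$-neighborhood, with $|\chi^{(k)}|\le C_k\varrho^{-k}$. We make three successive corrections $\xx\mapsto\xx+\chi\,\delta\xx$, where each $\delta\xx$ is defined for $\la\in\Lambda'$. At each stage $\xx$ denotes the current state. We write $f\prec\varsigma$ if $\|f\|_0\le N^C\varsigma$ on $\Lambda'$.

\paragraph*{Controlled quantities.}
Call a number, function or symbol $f$ \emph{controlled} if, on $\Lambda'$ and for all $s$,
\begin{equation}\label{controlled}
\|f\|_{s,0}\le C_sN^C\Gamma_s,\qquad\|f\|_{s,k_0}\le C_sN^{C(s+1)},\qquad\|f\|_{s,k_0+1}\le C_sN^{C(s+1)}\Gamma_0 .
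\end{equation}
The components of an admissible state of degree $N$ are controlled, by Bernstein's inequality. The same inequality gives $\Gamma_{s+s'}\le C_{s,s'}N^{s'}\Gamma_s$, so a fixed loss of derivatives on the torus only increases $C$. The following operations preserve \eqref{controlled}:
\begin{itemize}
\item evaluating our smooth tame maps at the state, and applying linear operators such as $\mathcal A^{-1}$ and $\mathcal B^{-1}$ that depend on the state in a smooth tame way;
\item taking products, and applying $\#$, $\Op$ and $\Pi_N$;
\item multiplying the modes $|m|\le N$ by factors whose derivatives in $(\la,\xi)$ are bounded by $N^C$ up to order $k_0$, and by $N^C\Gamma_0$ at order $k_0+1$.
\end{itemize}
For the first bound in \eqref{controlled}, this follows from \eqref{tame} and \eqref{product}: these estimates are linear in the high norm, and the low norms are at most $N^C$. For the other two it follows from the chain rule, since each term contains at most one factor differentiated $k_0+1$ times in $(\la,\xi)$. Differentiating a shift $\xi+\nu\cdot m$ produces a factor $m$, which is a loss of one derivative on the torus. In particular $E$ is controlled, and so is every quantity defined in the three corrections below.

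Throughout the proof $\Gamma_{3A}\le N^{5\beta}$. If $f$ is controlled and $s$ is below a fixed bound, then
\begin{equation}\label{tail}
\|f-\Pi_Nf\|_s\le N^{C-3A}\Gamma_{3A}\le N^{-2A},\qquad\|f\|_s\le N^C\|f\|_0+N^{-2A}.
\end{equation}
Thus a bound $f\prec N^{-A}$ or $f\prec N^{-2A}$ also holds in these stronger norms. We use this without further comment.

\paragraph*{The divisors.}
The expressions in \eqref{nonres} have Lipschitz constant at most $CN$ in $\la$. On $\Lambda'$ they are therefore at least $3N^{-\tau}$ in modulus. They stay above $2N^{-\tau}$ if $\nu$ changes by an amount $\prec N^{-A}$. For every $\xi$, at least one of $\xi$ and $\xi+\nu\cdot m$ is then at distance at least $N^{-\tau}$ from $\mathcal Z$. Letting $j,j'\to\infty$ with $j-j'$ fixed also gives $\dist(\nu\cdot m,\pi\ZZ)\ge2N^{-\tau}$.

Apply \eqref{detbound} to the initial state, where the last term is $\prec N^{-A}$. We obtain, on $\Lambda'$, for $0<|m|\le N$ and all $\xi$,
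\begin{equation}\label{divisors}
|\det M(\nu\cdot m)|\ge N^{-C},\qquad|\sin(\nu\cdot m)|\ge N^{-C},\qquad
|\det M(\xi)|+|\det M(\xi+\nu\cdot m)|\ge N^{-C}.
\end{equation}

For each correction we assume that the current state is admissible and of degree $N$, that $E\prec N^{-A}$, and that \eqref{divisors} holds. We construct a controlled $\delta\xx\prec N^{-A}$ of degree $N$ such that the $i$-th correction gives $E_i(\xx+\delta\xx)\prec N^{-2A}$. The assumptions are recovered at the end.

\paragraph*{First correction: $g$ and $\om$.}
If $f$ is odd, the mean of $\mathcal Uf$ lies in the real span of the $n$ vectors $\ii(\ee_i-\ee_{-i})$. At $\xx^0$, with $\ep=0$, we have $\p_{\om_i}E_1=a_id'(\bom_i)\sin\theta_i$. By \eqref{values}, $\mathcal U$ maps this function to the constant $\frac{a_i}{2\ii}(\ee_i-\ee_{-i})$. For small $\delta_0$ there is therefore a unique $\delta\om\in\RR^n$ such that
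\[
F=\mathcal U\big(E_1+\delta\om\cdot\p_\om E_1\big)
\]
has mean zero. It is found by inverting a matrix close to a fixed invertible one, so $\delta\om\prec N^{-A}$. Put
\[
\yy=-\sum_{0<|m|\le N}M(\nu\cdot m)^{-1}F_me^{\ii m\cdot\vt}.
\]
Define $f$ by requiring that $\mathcal Bf$ be the $\ee_0$-component of $\Op(O^{-1}\#W\#V)\yy$, and let $\delta g=\Pi_Nf$. The functions $\yy,f,\delta g$ are odd and $\prec N^{-A}$. We have
\[
\Op(U\#\mathbf K\#V)\yy+F=\Op(E_3)\yy+(F-\Pi_NF)\prec N^{-2A},
\]
also in the norm of $\mathbb W$. Apply $\Op(L^{-1}\#W)\Op(U)^{-1}$, which is bounded from $\mathbb W$ to $C^0$, and take the $\ee_0$-component. By \eqref{bigK},
\[
\Op(K)\mathcal Bf+\mathcal A^{-1}\big(E_1+\delta\om\cdot\p_\om E_1\big)\prec N^{-2A}.
\]
Now apply $\mathcal A$. We have $\mathcal Rf\prec N^{-2A}$ by \eqref{rem}, and $\mathcal L(f-\delta g)\prec N^{-2A}$ by \eqref{tail}. Hence
\[
E_1+\mathcal L\,\delta g+\delta\om\cdot\p_\om E_1\prec N^{-2A}.
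\]
By Taylor's formula, the new $E_1$ is $\prec N^{-2A}$.

\paragraph*{Second correction: $\eta$ and $\alpha$.}
Let $F=E_2\circ\vt_R^{-1}$, which is even. Set
\[
\dot\alpha=-F_0,\qquad f=-\sum_{0<|m|\le N}\frac{F_m}{\ii\sin(\nu\cdot m)}e^{\ii m\cdot\vt}.
\]
Then $f$ is odd, both $\dot\alpha$ and $f$ are $\prec N^{-A}$, and
\[
\dot\alpha+\tfrac12\big[f(\vt+\nu)-f(\vt-\nu)\big]=-\Pi_NF .
\]
By \eqref{eikonal} and $\om=\alpha\nu$, the vector field $D_t\mp c\p_r$ annihilates $\vt\pm\nu X$. The functions
\[
(1+\dot\alpha)(T\pm X)+f(\vt\pm\nu X)
\]
therefore solve \eqref{eikonal}, with $\alpha$ replaced by $(1+\dot\alpha)\alpha$ and $\eta$ replaced by $(1+\dot\alpha)\eta+f(\theta+\nu\eta)$. For this solution the residual $E_2$ is replaced by
\begin{multline*}
E_2+\dot\alpha(1+E_2)+\tfrac12\big[f(\vt_R+\nu(1+E_2))-f(\vt_R-\nu(1+E_2))\big]\\
=(F-\Pi_NF)\circ\vt_R+O\big((|\dot\alpha|+\|f\|_1)\|E_2\|_0\big)\prec N^{-2A}.
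\end{multline*}
We take $\delta\alpha=\dot\alpha\alpha$ and $\delta\eta=\Pi_N\big(\dot\alpha\eta+f(\theta+\nu\eta)\big)$. By \eqref{tail} and \eqref{lip}, the truncation adds an error $\prec N^{-2A}$.

\paragraph*{Third correction: $U$, $V$ and $M$.}
Write $P=E_3$. For $0<|m|\le N$ let $\Delta=\det M(\xi)$ and $\Delta'=\det M(\xi+\nu\cdot m)$, and define
\[
\dot U_m=-\frac{\Delta}{\Delta^2+\Delta'^2}\,P_m(\xi)\adj M(\xi),\qquad
\dot V_m=-\frac{\Delta'}{\Delta^2+\Delta'^2}\,\adj M(\xi+\nu\cdot m)\,P_m(\xi).
\]
Here $\adj$ is the adjugate matrix, and all other Fourier coefficients are zero. These symbols are decaying, reversible and $\prec N^{-A}$. They satisfy
\[
\dot U_mM(\xi)+M(\xi+\nu\cdot m)\dot V_m=-P_m .
\]
Consequently
\[
(\Id+\dot U)\#(M+P)\#(\Id+\dot V)-(M+P_0)=(P-\Pi_NP)+\dot U\#P+P\#\dot V+\dot U\#(M+P)\#\dot V,
\]
and the right side is $\prec N^{-2A}$. We take
\[
\delta U=\Pi_N(\dot U\#U),\qquad\delta V=\Pi_N(V\#\dot V),\qquad\delta M=P_0 .
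\]
Since $M+P=U\#\mathbf K\#V$, and the truncations cost $\prec N^{-2A}$, the new $E_3$ is $\prec N^{-2A}$.

\paragraph*{Recovering the assumptions.}
Each $\chi\,\delta\xx$ is defined on all of $I$, is controlled, and has degree $N$. Each correction thus multiplies $\Gamma_s$ by at most $C_sN^C$. This gives \eqref{growth}, and the bound $\Gamma_{3A}\le N^{5\beta}$ used above. Interpolate in $(\la,\xi)$ between the orders $0$ and $k_0+1$, and use Bernstein's inequality on the torus:
\[
\|\chi\,\delta\xx\|_{s_0,k_0}\le N^{C}N^{-A/(k_0+1)}N^{5\beta}\le N^{-2},
\]
because $A/(k_0+1)\ge13\beta$. This gives \eqref{increment} and shows that the intermediate states are admissible. By \eqref{lip}, they satisfy $E\prec N^{-A}$ on $\Lambda'$. The vector $\nu$ changes by an amount $\prec N^{-A}$, and $M$ changes only in the last correction, so \eqref{divisors} remains valid when it is used.

Finally, the second correction leaves $E_1$ unchanged, and the third leaves $E_1$ and $E_2$ unchanged. Where $\chi=1$, all three residuals of the final state are therefore $\prec N^{-2A}$. This is \eqref{newres}.
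\end{proof}

\subsection{Convergence, proof of Theorem \ref{main}}

Let $N_0=\ep^{-1/(A+1)}$ and $N_{l+1}=N_l^{3/2}$, and start from $\xx_0=\xx^0$. By \eqref{lip}, $\|E(\xx_0)\|_0\le N_0^{-A}$ on $I$ when $\ep$ is small. Set $\Lambda_{-1}=I$. Given $\xx_l$, let $\Lambda_l$ be the set of $\la\in\Lambda_{l-1}$ that are $N_l$-non-resonant for $\xx_l$. Let $\xx_{l+1}$ be the state given by Proposition \ref{step} for $\xx_l$, $N_l$ and $\Lambda_l$.

For small $\ep$ the hypotheses of the proposition hold at every step, because
\[
\sum_lN_l^{-1}\le\frac{\delta_0}2,\qquad C_{3A}N_l^{5\beta}\le N_{l+1}^{4\beta},\qquad N_l^{\beta-2A}\le N_{l+1}^{-A},\qquad2N_{l+1}^{-\tau-2}\le N_l^{-\tau-2}.
\]
The set $\Lambda_\ep=\bigcap_l\Lambda_l$ is closed. By Lemma \ref{measure},
\[
|I\setminus\Lambda_\ep|\le C\sum_lN_l^{-1}\le C\ep^{1/(A+1)}.
\]

By \eqref{growth}, $\Gamma_s(\xx_l)\le C_s^{\,l}N_l^{2\beta}\le C_s'N_l^{3\beta}$ for every $s$. Interpolation with \eqref{increment} gives
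\[
\|\xx_{l+1}-\xx_l\|_{s,0}\le C_s\|\xx_{l+1}-\xx_l\|_{0,0}^{1/2}\|\xx_{l+1}-\xx_l\|_{2s,0}^{1/2}\le C_s''N_l^{3\beta-A/2}.
\]
Hence the components $(g_l,\om_l,\alpha_l)$ converge in $C^\infty$ to a limit $(g,\om,\alpha)$. For $\la\in\Lambda_\ep$, \eqref{newres} gives $\FF(\ep g,\om,\la)=0$. The functions $\phi$ and $R$ of Proposition \ref{center} then solve \eqref{cont}--\eqref{kin}.

By \eqref{increment} and Bernstein's inequality,
\[
|\om-\bom|+\|g-g^0\|_{s_0+2}\le CN_0^{2\beta-A}\le C\ep^{1/2}.
\]
Taylor's formula for the maps of Proposition \ref{center} now yields \eqref{expansion}.

It remains to check that the frequencies are independent. Let $m\ne0$ and $\la\in\Lambda_\ep$. For large $l$, condition \eqref{nonres} with $j=j'=0$ gives $|\nu_l\cdot m|\ge4N_l^{-\tau}$, where $\nu_l=\om_l/\alpha_l$. On the other hand $|\nu_l-\om/\alpha|\le CN_l^{\beta-A}$, and $A>\beta+\tau$. Hence $\om\cdot m\ne0$. \qed

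\subsection{Almost every sound speed, proof of Theorem \ref{ae}}

Apply Theorem \ref{main} with $\ep=2^{-l}$. By the Borel--Cantelli lemma, almost every $\la\in I$ belongs to $\Lambda_{2^{-l}}$ for all large $l$. There are countably many choices of $n$, of $j_1,\dots,j_n$, of nonzero rational $a_i$, and of intervals $I$ with rational endpoints. For almost every $\la\in(0,1/\gamma)$, the conclusion therefore holds for all these choices at once.

Fix such a $\la$. The phases in \eqref{modes} can be matched by the choice of $\theta_0$. By \eqref{expansion} and $\om\to\bom$, the assertion holds for every $\phi_{\rm lin}$ with rational amplitudes. A diagonal argument extends it to all amplitudes. Finally, $\kappa\mapsto\la$ in \eqref{lambda} is a diffeomorphism from $(0,\infty)$ onto $(0,1/\gamma)$, so the exceptional set of $\kappa$ has measure zero. \qed

\appendix
\section{Basic estimates}\label{app}

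We use the following facts from Hamilton \cite[Part II]{Ha}. A continuous map $F$ between spaces of smooth functions is \emph{tame} if, near each point and for some $s_0$, one has $\|F(x)\|_s\le C_s(1+\|x\|_{s+s_0})$ for all $s$. It is \emph{smooth tame} if it is smooth and it and all its derivatives are tame. If a tame map is linear in one argument $f$, then locally in $x$
\begin{equation}\label{tame}
\|F(x)f\|_s\le C_s\big(\|f\|_{s+s_0}+\|x\|_{s+s_0}\|f\|_{s_0}\big).
\end{equation}
The analogous estimate holds for multilinear maps.

Compositions of smooth tame maps are smooth tame. Nonlinear differential operators, composition of functions, and inversion of diffeomorphisms are smooth tame. So is the division of an odd function by $r$, since $f/r=\int_0^1f_r(\theta,sr)\,ds$. The spaces $\RR^n$, $C^\infty(\TT^n)$ and $C^\infty(\Omega)$ are tame Fr\'echet spaces. So is the subspace of functions even in $r$, being a direct summand.

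\begin{thm}[Nash--Moser; {\cite[Part III, Theorem 1.1.1]{Ha}}]\label{NM}
Let $F$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. Suppose that $F'(x)$ is invertible for every $x$, and that $(x,f)\mapsto F'(x)^{-1}f$ is smooth tame. Then $F$ is locally invertible, and its local inverses are smooth tame.
\end{thm}

\begin{lem}\label{linear}
The solution of a linear system
\begin{equation}\label{transport}
\p_rz_a+\mathsf v_a\cdot\p_\theta z_a=\sum_bc_{ab}z_b+f_a\quad\text{in }\Omega,\qquad z_a|_{r=0}\ \text{given},
\end{equation}
with real vector fields $\mathsf v_a$, is a smooth tame function of the coefficients, the sources and the data. The solution of \eqref{riemann} is a smooth tame function of $(q,\nu)$.
\end{lem}

\begin{proof}
Existence and uniqueness follow by integrating along characteristics and iterating. Differentiate \eqref{transport} $s$ times in $\theta$ and use the interpolation inequality for products. With $\mathsf c=(\mathsf v,c)$ bounded in $C^1$, and $z(r)=z(\cdot,r)$, we get
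\[
\|z(r)\|_s\le C_s\big(\|z(0)\|_s+\|f\|_s\big)+C_s\Big|\int_0^r\big(\|z(r')\|_s+\|\mathsf c\|_s\|z(r')\|_1\big)\,dr'\Big| .
\]
Gr\"onwall's inequality, first for $s=1$ and then for all $s$, gives a tame bound. Derivatives in $r$ are read off from the equation. The Volterra equation \eqref{riemann}, with a general smooth function in place of $1$, is estimated in the same way. Continuity follows by applying these estimates to differences. Finally, a smooth tame family of linear maps whose inverses are continuous and tame has smooth tame inverses \cite[Part II, Theorem 3.1.1]{Ha}.
\end{proof}

\begin{lem}[Cf.\ \cite{Ru}]\label{sublevel}
Let $f\in C^{k_0}(I)$ be real. Suppose that $|f^{(k)}|\le C_0$ for $1\le k\le k_0$, and that $\max_{1\le k<k_0}|f^{(k)}|\ge c_0>0$ at every point. Then $|\{|f|\le\varsigma\}|\le C\varsigma^{1/k_0}$ for all $\varsigma>0$, where $C$ depends only on $k_0,c_0,C_0$ and $|I|$.
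\end{lem}

\begin{proof}
We may assume $\varsigma\le1$. Divide $I$ into intervals of length at most $c_0/(2C_0)$. On each of them $|f^{(k)}|\ge c_0/2$ for some $1\le k<k_0$. If the sublevel set has measure $\ell$ in such an interval, it contains $k+1$ points at mutual distances at least $\ell/(2k)$. The $k$-th divided difference of $f$ at these points is at most $C\varsigma\ell^{-k}$ in modulus. By the mean value theorem it is at least $c_0/(2\,k!)$. Hence $\ell\le C\varsigma^{1/k}\le C\varsigma^{1/k_0}$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto, Time quasi-periodic gravity water waves in finite depth, \emph{Invent. Math.} 214 (2018).

\bibitem{BBM} D. Bambusi, M. Berti, E. Magistrelli, Degenerate KAM theory for partial differential equations, \emph{J. Differential Equations} 250 (2011).

\bibitem{BBP} M. Berti, L. Biasco, M. Procesi, KAM for reversible derivative wave equations, \emph{Arch. Ration. Mech. Anal.} 212 (2014).

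\bibitem{BFPT} M. Berti, R. Feola, M. Procesi, S. Terracina, Reducibility of Klein--Gordon equations with maximal order perturbations, preprint (2024).

\bibitem{BM} M. Berti, R. Montalto, Quasi-periodic standing wave solutions of gravity-capillary water waves, \emph{Mem. Amer. Math. Soc.} 263 (2020).

\bibitem{Che} W. Chester, Acoustic resonance in spherically symmetric waves, \emph{Proc. Roy. Soc. London A} 434 (1991).

\bibitem{Ch} D. Christodoulou, \emph{The Formation of Shocks in 3-Dimensional Fluids}, EMS, 2007.

\bibitem{CHS} D. Coutand, J. Hole, S. Shkoller, Well-posedness of the free-boundary compressible 3-D Euler equations with surface tension and the zero surface tension limit, \emph{SIAM J. Math. Anal.} 45 (2013).

\bibitem{DL} M. M. Disconzi, C. Luo, On the incompressible limit for the compressible free-boundary Euler equations with surface tension in the case of a liquid, \emph{Arch. Ration. Mech. Anal.} 237 (2020); arXiv:1901.09799.

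\bibitem{GL} J. Glimm, P. D. Lax, Decay of solutions of systems of nonlinear hyperbolic conservation laws, \emph{Mem. Amer. Math. Soc.} 101 (1970).

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} 7 (1982), 65--222.

\bibitem{HLW} J. Huang, S. Li, C. Wang, Local well-posedness for compressible capillary-gravity water waves with acute contact angles, arXiv:2608.16007.

\bibitem{Ku} S. B. Kuksin, Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum, \emph{Funct. Anal. Appl.} 21 (1987).

\bibitem{La} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, \emph{J. Math. Phys.} 5 (1964).

\bibitem{Li} H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, \emph{Comm. Math. Phys.} 260 (2005).

\bibitem{LL} H. Lindblad, C. Luo, A priori estimates for the compressible Euler equations for a liquid with free surface boundary and the incompressible limit, \emph{Comm. Pure Appl. Math.} 71 (2018).

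\bibitem{LZ} C. Luo, J. Zhang, Compressible gravity-capillary water waves with vorticity: local well-posedness, incompressible and zero-surface-tension limits, arXiv:2211.03600.

\bibitem{LuZ} T. Luo, R. Zhang, Low regularity well-posedness of a free boundary problem for compressible liquids, arXiv:2609.40163.

\bibitem{MRS} A. Majda, R. Rosales, M. Schonbek, A canonical system of integrodifferential equations arising in resonant nonlinear acoustics, \emph{Stud. Appl. Math.} 79 (1988).

\bibitem{Mon} R. Montalto, Quasi-periodic solutions of forced Kirchhoff equation, \emph{NoDEA} 24 (2017).

\bibitem{Mo} J. Moser, A rapidly convergent iteration method and non-linear differential equations II, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1966).

\bibitem{Pe} R. L. Pego, Some explicit resonating waves in weakly nonlinear gas dynamics, \emph{Stud. Appl. Math.} 79 (1988).

\bibitem{PT} P. I. Plotnikov, J. F. Toland, Nash--Moser theory for standing water waves, \emph{Arch. Ration. Mech. Anal.} 159 (2001).

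\bibitem{Ru} H. R\"ussmann, Invariant tori in non-degenerate nearly integrable Hamiltonian systems, \emph{Regul. Chaotic Dyn.} 6 (2001).

\bibitem{SR} M. Shefter, R. R. Rosales, Quasiperiodic solutions in weakly nonlinear gas dynamics. Part I. Numerical results in the inviscid case, \emph{Stud. Appl. Math.} 103 (1999).

\bibitem{Si} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, \emph{Comm. Math. Phys.} 101 (1985).

\bibitem{TY} B. Temple, R. Young, The nonlinear theory of sound, preprint (2023).

\bibitem{Wa} C. E. Wayne, Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory, \emph{Comm. Math. Phys.} 127 (1990).

\bibitem{Ze} E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, \emph{Comm. Pure Appl. Math.} 28 (1975).

\end{thebibliography}

\end{document}
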